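# Masur's criterion and the Veech dichotomy for translation surfaces of finite area

Claude

*Autonomous unpublished manuscript*

**Abstract.** Treviño proved that the horizontal flow on a finite-area translation surface is ergodic if its Teichmüller orbit does not diverge modulo the Veech group. We replace non-divergence by an integral test that allows divergence. When the Veech group is a lattice, we show that the criterion is necessary and sufficient and gives unique ergodicity. This follows from a rigidity theorem: every finite-area translation surface with a lattice Veech group is of finite type. Finally, we disprove the conjecture of Hooper and Treviño that non-divergence always implies unique ergodicity.

## 1. Introduction

A *translation surface* $S$ is a connected surface with an atlas whose transition maps are translations. Cone points are removed, and nothing is assumed about the topology of $S$ or its metric completion. We assume that the area measure $\mu$ is finite, and normalize it to have mass one.

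Let $\mathrm{Aff}(S)$ be the group of orientation-preserving affine automorphisms. Their derivatives form the *Veech group* $\Gamma(S)\subset SL_2(\mathbb R)$. Put

$$g_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\qquad d(t)=\inf_{\gamma\in\Gamma(S)}\log\|g_t\gamma\|^2 .$$

Thus $d(t)$ is the distance from the starting point of the Teichmüller geodesic to its position at time $t$, measured in $\Gamma(S)\backslash\mathbb H$ with curvature $-1$. An *invariant measure* is a Borel measure carried by the complete horizontal trajectories and preserved by the horizontal flow.

### Known results

For closed surfaces, Masur [M] proved that non-divergence in moduli space implies unique ergodicity. The main theorem of [T] is the following analogue.

**Theorem (Treviño).** *If $\liminf_{t\to\infty}d(t)<\infty$, then the horizontal flow is ergodic for $\mu$.*

Three issues remained.

1. **Divergent orbits.** Treviño also gave a geometric integral test [T, Theorem 2]. Applied to affine images of a fixed compact subsurface, it gives ergodicity when $\int_0^\infty e^{-3d(t)}dt=\infty$. Hooper and Treviño [HT] used that test to study finite covers. For closed surfaces there are stronger systole criteria [T, CT], which depend on the topology being finite.

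2. **Lattices.** Treviño deduced that a lattice Veech group gives ergodicity in almost every direction. He asked whether such a surface can have infinite genus, and whether every direction is ergodic or completely periodic. The existence question is recorded as open in [HT] and [ARSVW].

3. **Unique ergodicity.** Hooper and Treviño [HT, §1] conjectured that the hypothesis of Treviño's theorem implies unique ergodicity. Special cases were proved in [H] and [T2].

### New results

For a translation surface $Z$ of area at most one, put

$$d_Z(t)=\inf\{\log\|g_t\,Dj\|^2:\ j:Z\to S\text{ is an affine embedding},\ Dj\in SL_2(\mathbb R)\}.$$

Automorphisms are embeddings, so $d_S\le d$.

**Theorem A.** *Suppose there are surfaces $Z$ of area arbitrarily close to one with $\int_0^\infty e^{-2d_Z(t)}dt=\infty$. Then almost every horizontal trajectory of $S$ is complete, and the horizontal flow is ergodic. In particular, this holds if*

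$$\int_0^\infty e^{-2d(t)}\,dt=\infty. \tag{1}$$

Since $d$ is 1-Lipschitz, Treviño's hypothesis implies (1). Condition (1) allows $d(t)\le\frac12\log t+C$, where the earlier test allows $\frac13\log t+C$.

Our main result is the following.

**Theorem B.** *If $S$ has finite area and $\Gamma(S)$ contains a lattice of $SL_2(\mathbb R)$, then $S$ is a closed translation surface with finitely many points removed.*

Finite area is essential, as the infinite staircase [HHW] shows. Theorem B answers both questions in item 2 and gives the optimal form of Treviño's theorem for lattices.

**Corollary.** *If $S$ has finite area and $\Gamma(S)$ is a lattice, the following are equivalent:*

- *$\liminf d(t)<\infty$;*
- *condition (1) holds;*
- *the horizontal flow is ergodic;*
- *it is uniquely ergodic;*
- *it is not completely periodic.*

For general Veech groups the conjecture in item 3 fails, even for minimal flows.

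**Theorem C.** *There is a finite-area translation surface with $\mathrm{diag}(1/3,3)\in\Gamma(S)$ on which every horizontal leaf of infinite length is dense, and which has infinitely many mutually singular invariant probability measures.*

The following form of uniqueness does hold in general.

**Proposition D.** *Suppose $\liminf d(t)<\infty$. Choose $t_n\to\infty$ and $\varphi_n\in\mathrm{Aff}(S)$ with $g_{t_n}(D\varphi_n)^{-1}$ bounded. Then $\mu$ is the only invariant probability measure $\nu$ such that $(\varphi_n(x))_n$ has an accumulation point in $S$ for $\nu$-almost every $x$.*

We do not know whether the exponent 2 in (1) is optimal in infinite genus. Treviño's question about Veech groups that are merely of the first kind is not addressed here.

### Sources of the ideas

The proof of Theorem A follows Treviño's scheme, in which an integrable quantity must be small along a subsequence. We use a square function in place of his Hodge-theoretic quantity.

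Lemma 1 adapts a Fourier-mode argument going back to Guillemin and Kazhdan [GK]. For flat surfaces, see Forni and Moll [FM] and also [O].

The surface in Theorem C is built by cutting and stacking, in the spirit of [LT]. Its extra measures extend an odometer measure, as in the theory of Bratteli subdiagrams [BKK].

## 2. Proofs of Theorem A and Proposition D

### A square function

For $s\ge0$ and $u\in L^2(S)$, put $T_su(x)=u(x+se_2)$ if the upward trajectory of $x$ exists on $[0,s]$, and $T_su(x)=0$ otherwise. This is a contraction semigroup. It is strongly continuous because $C_c(S)$ is dense in $L^2(S)$.

Fix $\rho\in C_c^\infty(0,1)$ with $\rho\geq 0$ and $\int\rho=1$. Set

$$u_\varepsilon=\int\rho(s)T_{\varepsilon s}u\,ds,\qquad q_\varepsilon=\int\rho'(s)T_{\varepsilon s}u\,ds .$$

Then $u_\varepsilon\to u$ in $L^2$ as $\varepsilon\to0$. We claim that

$$\int_0^\infty\|q_\varepsilon\|_2^2\,\frac{d\varepsilon}{\varepsilon}<\infty. \tag{2}$$

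By Sz.-Nagy's dilation theorem, $T_s$ is the compression of a strongly continuous unitary group on a larger Hilbert space. Let $m_u$ be the spectral measure of $u$ for that group. Then

$$\|q_\varepsilon\|_2^2\le\int|\widehat{\rho'}(\varepsilon\lambda)|^2\,dm_u(\lambda).$$

The Schwartz function $\widehat{\rho'}$ vanishes at $0$. Hence $\int_0^\infty|\widehat{\rho'}(\varepsilon\lambda)|^2\,d\varepsilon/\varepsilon$ is bounded independently of $\lambda$, and (2) follows.

### Proof of Theorem A

Fix $Z$ with $\int e^{-2d_Z}=\infty$, and write $\delta=d_Z$. This function is nonnegative and 1-Lipschitz. Let $\Omega\subset Z$ be a connected, relatively compact domain with smooth boundary. By choosing $Z$ and $\Omega$, we can make the area $|\Omega|$ arbitrarily close to one. Choose $c>0$ so that every point of $\Omega$ is the centre of an embedded closed disc of radius $c$ in $Z$.

For each $t$, choose $j_t:Z\to S$ with $\|g_tDj_t\|^2\le e^{\delta(t)+1}$. Put $\xi_t=(Dj_t)^{-1}e_1$ and $\eta_t=(Dj_t)^{-1}e_2$. A matrix in $SL_2(\mathbb R)$ has the same norm as its inverse, so

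$$|\xi_t|\le e^{(\delta(t)+1-t)/2},\qquad |\eta_t|\le e^{(\delta(t)+1+t)/2},\qquad \det(\xi_t,\eta_t)=1. \tag{3}$$

**Completeness.** Since the integral diverges, $\delta(t)\le t/2$ for arbitrarily large $t$. Along these times $|\xi_t|\to0$. Horizontal trajectories starting in $j_t(\Omega)$ exist for time $c/|\xi_t|$ in both directions. So for every $L$, the points whose trajectories exist on $[-L,L]$ have measure at least $|\Omega|$. Letting $|\Omega|\to1$ shows that almost every trajectory is complete.

**Ergodicity.** Let $u$ be the indicator function of an invariant set, and put

$$\varepsilon(t)=c\,e^{-(\delta(t)+1+t)/2}.$$

This function is nonincreasing and tends to zero. Changing variables in (2) gives

$$\int_0^\infty\|q_{\varepsilon(t)}\|_2^2\,(1+\delta'(t))\,dt<\infty .$$

On the other hand, $\int_0^\infty e^{-2\delta}(1+\delta')\,dt=\infty$, because $|\int_0^Te^{-2\delta}\delta'\,dt|\le\frac12$ for every $T$. Since $1+\delta'\ge0$, there is a sequence $t_n\to\infty$ with

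$$e^{\delta(t_n)}\|q_{\varepsilon(t_n)}\|_2\to0. \tag{4}$$

Fix $t$ and write $\varepsilon=\varepsilon(t)$. By (3), $|\varepsilon\eta_t|\le c$. So on $\Omega$ the function $w_t=u_\varepsilon\circ j_t$ is given by

$$w_t(z)=\int\rho(s)\,(u\circ j_t)(z+\varepsilon s\eta_t)\,ds .$$

In the sense of distributions on $\Omega$, we have $\partial_{\xi_t}w_t=0$ and $\varepsilon\,\partial_{\eta_t}w_t=-q_\varepsilon\circ j_t$. By (3),

$$\|\nabla w_t\|_{L^2(\Omega)}=|\xi_t|\,\|\partial_{\eta_t}w_t\|_{L^2(\Omega)}\le c^{-1}e^{\delta(t)+1}\|q_\varepsilon\|_2 .$$

By (4) and the Poincaré inequality on $\Omega$, there are constants $c_n\in[0,1]$ with $\|w_{t_n}-c_n\|_{L^2(\Omega)}\to0$. Since $u_\varepsilon\to u$ in $L^2(S)$, it follows that $\|u-c_n\|_{L^2(j_{t_n}\Omega)}\to0$. Therefore

$$\operatorname{Var}(u)\le\limsup_n\|u-c_n\|_2^2\le1-|\Omega| .$$

Letting $|\Omega|\to1$ shows that $u$ is constant. ∎

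### Proof of Proposition D

For every compact $K\subset S$ we have $\mu(\limsup_n\varphi_n^{-1}K)\ge\mu(K)$, so $\mu$ has the stated property.

Now let $\nu$ have that property. Its absolutely continuous and singular parts are both invariant. The first is a multiple of $\mu$ by Theorem A. It remains to show that the singular part $\nu_s$ vanishes.

In a flow box, $\nu_s$ is the product of horizontal length and a singular transverse measure $\lambda$. By the differentiation theorem for singular measures, $\nu_s$-almost every $x$ satisfies $\lambda(I)/|I|\to\infty$ as the vertical interval $I$ centred at $x$ shrinks.

Suppose that $\varphi_n(x)$ accumulates in $S$ for such an $x$. Pull back embedded discs of a fixed radius about $\varphi_n(x)$. For some $c>0$ and infinitely many $n$, this shows that $x$ is the centre of an embedded rectangle of width $ce^{t_n/2}$ and height $ce^{-t_n/2}$. If $I_n$ is its central vertical interval, the rectangle has $\nu_s$-measure $c^2\lambda(I_n)/|I_n|$. This tends to infinity, which is impossible. Hence $\nu_s=0$. ∎

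## 3. Averaging decreases Dirichlet energy

We regard $\mathbb H$ as the space of Euclidean norms $|\cdot|_\tau$ on $\mathbb R^2$ with the standard area form. The distance and the action of $SL_2(\mathbb R)$ are given by

$$\operatorname{dist}(\tau,\tau')=\log\max_{v\ne0}\frac{|v|_\tau^2}{|v|_{\tau'}^2},\qquad |\gamma v|_{\gamma\tau}=|v|_\tau .$$

Each $\tau$ gives a flat metric on $S$ with area measure $\mu$. Let

$$E_\tau(f)=\int_S|\nabla f|_\tau^2\,d\mu$$

be the Dirichlet energy for that metric.

**Lemma 1.** *Let $\theta\mapsto\tau_\theta$ parametrize by angle a hyperbolic circle centred at $\tau$. Let $f_\theta$ be a smooth family of real functions on $S$ with a common compact support. Then*

$$E_\tau\Big(\int_0^{2\pi}f_\theta\,\frac{d\theta}{2\pi}\Big)\le\int_0^{2\pi}E_{\tau_\theta}(f_\theta)\,\frac{d\theta}{2\pi}.$$

*Proof.* Use a complex coordinate that is orthonormal for $\tau$. Let $R$ be the radius of the circle and put $r=\tanh(R/2)$. With a suitable origin and orientation for $\theta$, every real $f$ satisfies

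$$|\nabla f|_{\tau_\theta}^2=\frac{4\,|\bar\partial f-re^{i\theta}\partial f|^2}{1-r^2}.$$

Indeed, these quadratic forms have eigenvalues $e^{\pm R}$, and rotations of the plane translate $\theta$.

Expand $f_\theta=\sum_n\hat f_ne^{in\theta}$. Each $\hat f_n$ is smooth and compactly supported, so integration by parts gives $\|\partial\hat f_n\|_2=\|\bar\partial\hat f_n\|_2$. Call this number $\alpha_n$. It tends to zero as $|n|\to\infty$.

By Parseval's identity and the triangle inequality,

$$\int_0^{2\pi}E_{\tau_\theta}(f_\theta)\frac{d\theta}{2\pi}
=\frac4{1-r^2}\sum_n\|\bar\partial\hat f_n-r\,\partial\hat f_{n-1}\|_2^2
\ge\frac4{1-r^2}\sum_{n\le0}(\alpha_n-r\alpha_{n-1})^2 .$$

Now use the identity

$$(\alpha_n-r\alpha_{n-1})^2=(1-r^2)(\alpha_n^2-\alpha_{n-1}^2)+(r\alpha_n-\alpha_{n-1})^2 .$$

Dropping the last square and telescoping gives the lower bound $4\alpha_0^2=E_\tau(\hat f_0)$. ∎

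## 4. Proof of Theorem B

The plan is to construct functions $u_n\in C_c^\infty(S)$ that tend to $1$, have energy $O(1/n)$, and are supported where the flat injectivity radius is at least a constant times $e^{-n/2}$. Such functions force the hyperbolic area of $S$ to be finite.

Throughout, constants $C$ are independent of $n$.

### Step 0. Reductions and notation

We may assume that $S$ is not a torus. Let $T$ be the group of automorphisms of $S$ with derivative the identity. It acts freely. As a closed group of isometries of a connected Riemannian manifold, it is a Lie group acting properly.

The Lie algebra of $T$ consists of complete constant vector fields and is a $\Gamma(S)$-invariant subspace of $\mathbb R^2$. A lattice preserves no line. If the subspace were $\mathbb R^2$, then $S$ would be complete, hence a torus. So $T$ is discrete. A small disc then has pairwise disjoint $T$-translates, and finite area implies that $T$ is finite.

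The group $\Gamma(S)=\mathrm{Aff}(S)/T$ acts on $S/T$. The conclusion of the theorem passes to finite covers, so we may replace $S$ by $S/T$, which is still not a torus. By Selberg's lemma, we now have a torsion-free lattice $\Gamma$ acting on $S$, with each $\gamma\in\Gamma$ acting by an affine map of derivative $\gamma$.

The manifold

$$M=\Gamma\backslash(\mathbb H\times S)$$

has finite volume for the measure $d\tau\,d\mu$. We identify functions on $M$ with $\Gamma$-invariant functions on $\mathbb H\times S$. From now on, $\nabla$ and $\Delta$ act only in the $S$ variable, using the metric $\tau$. Define

$$\mathcal E(F)=\int_M|\nabla F|^2,\qquad PF(\tau,x)=\frac1{A}\int_{\operatorname{dist}(\tau,\tau')<1}F(\tau',x)\,d\tau',$$

where $A$ is the area of a hyperbolic disc of radius one.

The operator $P$ preserves positivity, constants and $C_c^\infty(M)$. Its kernel is symmetric, so it preserves integrals and is a self-adjoint contraction of $L^2(M)$.

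For $F\in\mathbb R+C_c^\infty(M)$, Lemma 1 and convexity bound $E_\tau(PF(\tau,\cdot))$ by the average of $E_{\tau'}(F(\tau',\cdot))$ over the unit disc about $\tau$. Integrating over $\Gamma\backslash\mathbb H$ gives

$$\mathcal E(PF)\le\mathcal E(F). \tag{5}$$

Let $\tau_0$ be the standard norm. Fix a closed disc $B\subset\mathbb H$ centred at $\tau_0$ that embeds in $\Gamma\backslash\mathbb H$.

### Step 1. A covering property

**Lemma 2.** *There are concentric embedded flat discs $U'\Subset U\Subset S$ such that $\overline U$ is covered by finitely many $\Gamma$-translates of $U'$.*

*Proof.* Let $U_s$, for $0<s\le3r$, be concentric embedded open discs of radius $s$. Choose $F\ge0$ in $C_c^\infty(M)$, with mean one and supported in the image of $B\times U_r$. Put

$$F_n=\frac1n\sum_{k=0}^{n-1}P^kF .$$

By the mean ergodic theorem, $F_n$ converges in $L^2(M)$ to a $P$-invariant function $F_\infty$ of mean one. By symmetry of the kernel,

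$$0=\langle F_\infty-PF_\infty,F_\infty\rangle=\frac1{2A}\int_M\int_{\operatorname{dist}(\tau,\tau')<1}|F_\infty(\tau,x)-F_\infty(\tau',x)|^2\,d\tau' .$$

Hence $F_\infty(\tau,x)=f(x)$ for a $\Gamma$-invariant function $f$ on $S$.

By (5) and convexity, $\mathcal E(F_n)\le\mathcal E(F)$. Weak compactness on $B\times S$ then gives $\nabla f\in L^2(S)$. The nonnegative quadratic form $v\mapsto\int_S(\partial_vf)^2d\mu$ on $\mathbb R^2$ is $\Gamma$-invariant. Since $\Gamma$ is unbounded and preserves no line, this form is zero. Thus $f\equiv1$.

Every smooth function $h$ on a circle of length $\ell$ satisfies

$$\max h^2\le\ell^{-1}\int h^2+2\int|hh'|.$$

Apply this to $F_n(\tau,\cdot)-1$ on $\partial U_s$. Since $F_n\to1$ in $L^2$ with bounded energy, the Cauchy–Schwarz inequality gives

$$\int_B\int_r^{2r}\max_{\partial U_s}|F_n(\tau,\cdot)-1|^2\,ds\,d\tau\to0 .$$

So for some $n$, some $\tau$ and some $s\in(r,2r)$, we have $F_n(\tau,x)>0$ at every $x\in\partial U_s$. For each such $x$ there is a $\tau'$ with $F(\tau',x)>0$, and hence $x\in\Gamma U_r$.

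Put $U=U_s$. The compact set $\overline U$ is covered by the translates of $U_r$ together with the discs $U_{s'}$ for $r<s'<s$. Take a finite subcover, and let $U'=U_{s'}$ with $s'$ close enough to $s$. ∎

Let $B'$ be a smaller closed disc concentric with $B$. Regard

$$K=B\times\overline U,\qquad K'=B'\times\overline{U'}$$

as subsets of $M$. Choose a smooth function $a:M\to[\frac12,1]$ that equals $\frac12$ on $K'$ and equals $1$ outside $K$.

### Step 2. Functions whose energy grows linearly

Define

$$W_0=0,\qquad V_n=PW_n,\qquad W_{n+1}=1+aV_n .$$

One can think of $W_n$ as the expected lifetime, truncated at $n$, of a random walk that is killed with probability $1-a$ at each step.

We have

$$W_{n+1}-(n+1)=aP(W_n-n)-n(1-a).$$

By induction, $W_n-n$ lies in $C_c^\infty(M)$, and its support is contained in

$$\{(\tau,x):\ (\tau',x)\in\Gamma K\text{ for some }\tau'\text{ with }\operatorname{dist}(\tau,\tau')\le n\}. \tag{6}$$

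Also $W_1-W_0=1$ and $W_{n+2}-W_{n+1}=aP(W_{n+1}-W_n)$. Therefore

$$0\le W_n\le W_{n+1}\le W_n+1. \tag{7}$$

**Lemma 3.** *We have $\mathcal E(W_n)\le Cn$. Moreover, $\int_{U'}W_n(\tau,x)\,d\mu(x)\le C$ for all $\tau\in B'$.*

*Proof.* *A mass bound.* Since $P$ preserves integrals, (7) gives

$$\frac12\int_{K'}V_n\le\int_M(1-a)V_n=\int_M(1+W_n-W_{n+1})\le\operatorname{vol}(M). \tag{8}$$

*A Harnack inequality.* By (7), $aV_n\le W_n$, so $PW_n\le2W_n$. Iterating gives $P^kW_n\le2^{k-1}V_n$ for $k\geq 1$.

For $k\ge2$, the kernel of $P^k$ on $\mathbb H$ is a continuous function of distance and is positive at distances less than $k$. Given $R$, take $k>R+1$. If $\operatorname{dist}(\tau,\tau')\le R$, the kernel of $P^k$ centred at $\tau'$ dominates a fixed positive multiple of the kernel of $P$ centred at $\tau$. Hence

$$V_n(\tau,x)\le C_R\,V_n(\tau',x)\qquad\text{whenever }\operatorname{dist}(\tau,\tau')\le R. \tag{9}$$

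Combining (8) and (9) gives

$$\int_{U'}V_n(\tau,x)\,d\mu(x)\le C\qquad(\tau\in B'). \tag{10}$$

Since $W_{n+1}\le1+V_n$, this proves the second assertion.

*A local $L^2$ bound.* By Lemma 2, $\overline U\subset\bigcup_{i=1}^N\gamma_iU'$. For $x\in\gamma_iU'$, $\tau\in B$ and $\tau'\in B'$, invariance and (9) give

$$V_n(\tau,x)=V_n(\gamma_i^{-1}\tau,\gamma_i^{-1}x)\le C\,V_n(\tau',\gamma_i^{-1}x).$$

Squaring and integrating yields $\int_KV_n^2\le C\int_{K'}V_n^2$.

On the disc $U'$, Rellich's compactness theorem gives Ehrling's inequality: for every $\epsilon>0$,

$$\int_{U'}h^2\le\epsilon\int_{U'}|\nabla h|^2+C_\epsilon\Big(\int_{U'}|h|\Big)^2 .$$

The metrics $\tau\in B'$ are uniformly comparable, so $C_\epsilon$ can be chosen independently of $\tau$. Together with (10), this shows that for every $\epsilon>0$,

$$\int_KV_n^2\le\epsilon\int_{K'}|\nabla V_n|^2+C_\epsilon' . \tag{11}$$

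*The energy increment.* We have the pointwise identity

$$|\nabla(aV_n)|^2=a^2|\nabla V_n|^2+\langle\nabla a,\nabla(aV_n^2)\rangle.$$

On each fibre $\{\tau\}\times S$ the function $a-1$ has compact support, so we may integrate by parts:

$$\begin{aligned}
\mathcal E(W_{n+1})&=\int_Ma^2|\nabla V_n|^2-\int_Ma(\Delta a)V_n^2\\
&\le\mathcal E(V_n)-\frac34\int_{K'}|\nabla V_n|^2+\|\Delta a\|_\infty\int_KV_n^2 .
\end{aligned}$$

Choose $\epsilon$ in (11) with $\epsilon\|\Delta a\|_\infty\le\frac34$. Using (5), we obtain

$$\mathcal E(W_{n+1})\le\mathcal E(V_n)+C\le\mathcal E(W_n)+C.$$

The first assertion follows by induction. ∎

### Step 3. The cutoff functions

By Lemma 3, for each $n\geq 1$ there is $\tau_n\in B'$ with $E_{\tau_n}(W_n(\tau_n,\cdot))\le Cn$. Put

$$u_n=1-\frac1nW_n(\tau_n,\cdot)\in C_c^\infty(S).$$

From now on we use only the standard metric $\tau_0$. The functions $u_n$ have three properties.

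**(a)** $\int_S|\nabla u_n|^2d\mu\le C/n$.

This holds because the metrics $\tau_n$ are uniformly comparable to $\tau_0$.

**(b)** $u_n\to1$ in $L^2_{\mathrm{loc}}(S)$.

Lemma 3 gives $u_n\to1$ in $L^1(U')$. Combine this with (a) and the Poincaré inequality on connected, relatively compact smooth domains containing $U'$.

**(c)** Every $x\in\operatorname{supp}u_n$ is the centre of an embedded flat disc of radius $ce^{-n/2}$, where $c>0$ is fixed.

By compactness and $\Gamma$-invariance, there is $r_0>0$ such that $x$ is the centre of an embedded $\tau'$-disc of radius $r_0$ whenever $(\tau',x)\in\Gamma K$. If $x\in\operatorname{supp}u_n$, then (6) provides such a $\tau'$ with $\operatorname{dist}(\tau_0,\tau')\le n+C$. The $\tau'$-disc contains a standard disc of radius $r_0e^{-(n+C)/2}$.

### Step 4. The hyperbolic area is finite

The form $dz$ is a nonzero square-integrable holomorphic form on $S$. The sphere, $\mathbb C$ and $\mathbb C^*$ carry no such form, and $S$ is not a torus. By uniformization, $S$ therefore has a complete conformal metric $e^\psi|dz|$ of curvature $-1$. Here $\psi$ is a globally defined smooth function, and

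$$\Delta\psi=e^{2\psi}.$$

By the Schwarz–Pick lemma, $e^{\psi(x)}\le2/r$ whenever $x$ is the centre of an embedded flat disc of radius $r$. So (c) gives $\psi\le n/2+C$ on $\operatorname{supp}u_n$. For large $n$, the function $h_n=n-\psi$ is thus positive on a neighbourhood of $\operatorname{supp}u_n$. There we have

$$|\nabla u_n|^2-\Big\langle\nabla\frac{u_n^2}{h_n},\nabla h_n\Big\rangle=\Big|\nabla u_n-\frac{u_n}{h_n}\nabla h_n\Big|^2\ge0 .$$

Integrate by parts, multiply by $n$, and use (a):

$$\int_{\operatorname{supp}u_n}u_n^2\,\frac{n}{n-\psi}\,e^{2\psi}\,d\mu\le n\int_S|\nabla u_n|^2d\mu\le C .$$

By (b), a subsequence of $(u_n)$ tends to $1$ almost everywhere. Fatou's lemma gives

$$\int_Se^{2\psi}\,d\mu<\infty .$$

A Riemann surface of finite hyperbolic area is a closed Riemann surface $\overline S$ with finitely many points removed. Since $dz$ is square-integrable, it extends holomorphically across those points. This proves Theorem B. ∎

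### Proof of the Corollary

Affine automorphisms are bi-Lipschitz, so they extend to $\overline S$. Thus $\Gamma(S)$ lies in the discrete Veech group of $\overline S$, and it has finite index there because it is a lattice.

By Veech's theorem [V], either the horizontal direction of $\overline S$ is fixed by a parabolic element and is completely periodic, or it is fixed by no parabolic element and is uniquely ergodic.

In the first case the geodesic runs straight out a cusp, so $d(t)\ge t-C$ and all five conditions fail. In the second case it returns to a compact set at arbitrarily large times, and all five hold. ∎

## 5. Proof of Theorem C

In this section we do not normalize the area.

### The surface

Consider the directed graph with vertices $a_m,b_m$ for $m\ge0$. Each vertex has three outgoing edges, labelled $0,1,2$, with the following endpoints.

| vertex | edge 0 | edge 1 | edge 2 |
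|---|---|---|---|
| $a_m$ | $a_{m+1}$ | $a_0$ | $b_{2m}$ |
| $b_m$ | $b_{m+1}$ | $a_0$ | $b_{m+1}$ |

Give the vertices the widths

$$w(a_m)=3^{-m},\qquad w(b_m)=\frac13\Big(\frac23\Big)^m\sum_{0\le k\le m/2}\Big(\frac34\Big)^k .$$

Each of the two families has sum $3/2$. For every vertex $v$,

$$3w(v)=\sum_{\text{edges }u\to v}w(u). \tag{12}$$

For $v=a_0$, this says that the total width is $3$. For $v=a_{m+1}$ and $v=b_0$ it is immediate. For $v=b_m$ with $m\ge1$, it says that $3w(b_m)-2w(b_{m-1})$ equals $3^{-m/2}$ for even $m$ and $0$ for odd $m$, which follows from the formula.

Let $R_v=(0,w(v))\times(0,1)$ and $X=\bigsqcup_vR_v$. For each edge $e:u\to v$ with label $i$, define a map $f$ on the strip $(0,w(u))\times(\frac i3,\frac{i+1}3)\subset R_u$ by

$$f(x,y)=(x/3+c_e,\ 3y-i)\in R_v .$$

By (12), we can choose the offsets $c_e$ so that the image strips are disjoint and fill each $R_v$ up to a null set. Then $f$ is injective, and its domain and range are open sets of full measure in $X$.

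Let $S$ be the quotient of $\mathbb Z\times X$ by the identifications

$$(n,p)\sim(n+k,f^k(p))\qquad\text{whenever }k\geq 0\text{ and }f^k(p)\text{ is defined}.$$

The quotient map is open, and it embeds each $\{n\}\times X$ as an open set $X_n\subset S$. On $X_n$ we use the coordinates $(3^nx,3^{-n}y)$. All transition maps are then locally translations.

**$S$ is Hausdorff.** The branches of $f^k$ from $R_u$ to $R_v$ correspond to the finitely many paths of length $k$ from $u$ to $v$. Each branch is an affine map $L$ taking a full-width horizontal strip onto a full-height vertical strip. Its graph is exactly $\{(p,q)\in R_u\times R_v:q=Lp\}$, which is closed. So the equivalence relation is closed. An open quotient by a closed relation is Hausdorff.

**$S$ is connected.** Every rectangle of $X_n$ meets the copy of $R_{a_0}$ in $X_{n+1}$.

**$S$ has area $3$.** The sets $X_n$ all have area $3$ and agree up to null sets. In particular, $X_0$ is dense in $S$.

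**The Teichmüller orbit is periodic.** The map $\sigma(n,p)=(n-1,p)$ is an affine automorphism with derivative $\mathrm{diag}(1/3,3)$.

### Infinite leaves are dense

Call a full horizontal segment of a rectangle of $X_n$ a *plaque of level $n$*. Whether $f^k$ is defined at a point depends only on its height. Hence any two plaques that meet are nested. Plaques are open in their leaves, so the leaf through a point is the increasing union of the plaques containing that point.

A leaf of infinite length therefore determines a path $(v_n)$ in the graph, defined for all large $n$. Here $R_{v_n}$ is the rectangle containing the level-$n$ plaque in this increasing union. The leaf has length $\lim_n 3^nw(v_n)$.

Every infinite path is of one of three types:

1. it visits $a_0$ infinitely often;
2. eventually $v_n=b_{n+l}$ for a fixed integer $l$;
3. eventually $v_n=a_{n+l}$ for a fixed integer $l$.

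The third type gives a leaf of finite length. For the first two types we have the following property:

> For every $k$ there are arbitrarily large $n$ for which some path of length exactly $n-k$ runs from $a_0$ to $v_n$.

This holds because there is a loop at $a_0$, and $b_m$ can be reached from $a_0$ in at most $m/2+2$ steps.

Let $O\subset S$ be open and nonempty. There are a rectangle $R_u$ of $X_0$ and a triadic interval $J$, of length $3^{-k}$, such that every plaque of $R_u$ with height in $J$ meets $O$. After shrinking $J$, we may assume that its last ternary digit is $1$. The digits of $J$ then label a path of length $k$ from $u$ to $a_0$.

By the property above, we can extend this to a path of length $n$ ending at $v_n$. The corresponding branch of $f^n$ maps a strip of $R_u$ with heights in $J$ onto a full-height strip of $R_{v_n}$. Our leaf crosses that strip, so it contains a plaque of $R_u$ with height in $J$. It therefore meets $O$.

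### Other invariant measures

Let $\kappa$ be the standard probability measure on the middle-thirds Cantor set. For $n\ge0$, define a measure on the copy of $R_{b_n}$ in $X_n$ by

$$\nu_n=2^{-n}\,(3^n\,dx)\otimes\kappa .$$

The edges labelled $0$ and $2$ both lead from $b_n$ to $b_{n+1}$. By self-similarity of $\kappa$, the measure $\nu_n$ is the restriction of $\nu_{n+1}$ to the two corresponding vertical strips. So the sequence $(\nu_n)$ is increasing. Its total masses are

$$\Big(\frac32\Big)^nw(b_n)=\frac13\sum_{0\le k\le n/2}\Big(\frac34\Big)^k\longrightarrow\frac43 .$$

Hence $\nu_n$ converges in total variation to a finite nonzero measure $\nu$.

The factor $3^n dx$ is flat arclength on plaques of level $n$. So, outside a set of $\nu_n$-mass at most $|s|2^{-n}$, the time-$s$ horizontal flow is defined and stays in the same plaque. The push-forward of $\nu_n$ under this flow differs from $\nu_n$ by at most $2|s|2^{-n}$ in total variation. Letting $n\to\infty$ shows that $\nu$-almost every trajectory is complete and that $\nu$ is invariant.

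For $\nu$-almost every point, the path of its leaf satisfies $v_n=b_n$ for all large $n$. Each measure $\sigma^l_*\nu$ is also invariant, and its typical leaves satisfy $v_n=b_{n+l}$ for all large $n$. Thus the measures $\frac34\sigma_*^l\nu$, for $l\in\mathbb Z$, are mutually singular invariant probability measures. ∎

## References

[ARSVW] M. Artigiani, A. Randecker, C. Sadanand, F. Valdez, G. Weitze-Schmithüsen, *Veech groups of covers of the Chamanara surface*, arXiv:2504.00956.

[BKK] S. Bezuglyi, O. Karpel, J. Kwiatkowski, *Subdiagrams of Bratteli diagrams supporting finite invariant measures*, J. Math. Phys. Anal. Geom. 11 (2015).

[CT] J. Chaika, R. Treviño, *Logarithmic laws and unique ergodicity*, arXiv:1603.00076.

[FM] G. Forni, N. Moll, *Cohomological equation for geodesic flows on flat surfaces*, arXiv:2510.18128.

[GK] V. Guillemin, D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980).

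[H] W. P. Hooper, *The invariant measures of some infinite interval exchange maps*, Geom. Topol. 19 (2015); arXiv:1005.1902.

[HHW] W. P. Hooper, P. Hubert, B. Weiss, *Dynamics on the infinite staircase*, Discrete Contin. Dyn. Syst. 33 (2013).

[HT] W. P. Hooper, R. Treviño, *Indiscriminate covers of infinite translation surfaces are innocent, not devious*, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1503.00389.

[LT] K. Lindsey, R. Treviño, *Flat surface models of ergodic systems*, arXiv:1406.4807.

[M] H. Masur, *Hausdorff dimension of the set of nonergodic foliations of a quadratic differential*, Duke Math. J. 66 (1992).

[O] OpenAI, *Ergodicity of triangular billiards with an irrational angle*, preprint (2026), github.com/openai/math.

[T] R. Treviño, *On the ergodicity of flat surfaces of finite area*, Geom. Funct. Anal. 24 (2014); arXiv:1211.1313. Theorem numbers refer to the arXiv version.

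[T2] R. Treviño, *Flat surfaces, Bratteli diagrams, and unique ergodicity à la Masur*, arXiv:1604.03572.

[V] W. A. Veech, *Teichmüller curves in moduli space, Eisenstein series and an application to triangular billiards*, Invent. Math. 97 (1989).
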